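\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\title{Quasi-Isometries of Higher-Rank Solvable Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the quasi-isometries of nondegenerate solvable Lie groups $G=N\rtimes\R^k$, where $N$ is any simply connected nilpotent group and $G$ need not be unimodular. Unless the roots of $G$ admit a reflection resembling a simple reflection of a Weyl group, every quasi-isometry permutes the cosets of $\R^k$ and acts on all of them by one affine map, up to bounded error. This proves the product decomposition conjectured by Levitin (arXiv:2412.11290) for all Sol-type groups without rank-one factors. It also shows that the non-unimodular groups without such a reflection are quasi-isometric to no finitely generated group. The proof uses \textit{random flats} in asymptotic cones and a rigidity theorem for a differential inclusion.
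\end{abstract}

\section{Introduction}

A basic problem in the coarse geometry of solvable Lie groups is to decide how much algebraic structure a quasi-isometry must respect; see \cite{EskinFisher} for a survey. We study this problem for groups $G=N\rtimes A$, where $N$ is simply connected and nilpotent and $A=\R^k$. The Lie algebra of $N$ splits as $\n=\bigoplus\n_\alpha$, where $\alpha\in A^*$ and all eigenvalues of $\ad a$ on $\n_\alpha$ have real part $\alpha(a)$. The functionals $\alpha$ that occur are the \textit{roots}. We call $G$ \textit{nondegenerate}, of \textit{rank} $k$, if its roots are nonzero and span $A^*$. The projection $q:G\to A$ is the \textit{height}, and the cosets $nA$ are the \textit{flats}.

The central question is whether quasi-isometries preserve height. In rank one, Eskin--Fisher--Whyte showed that they do for Sol and its non-unimodular relatives \cite{EFW1,EFW2}, and Ferragut extended the non-unimodular case to two nilpotent factors \cite{Ferragut}. In higher rank, Peng treated unimodular groups with $N$ abelian \cite{Peng}. A recent preprint of OpenAI proves that height is preserved in all unimodular real-triangulable groups, and deduces the quasi-isometric rigidity of the class of virtually polycyclic groups \cite{OpenAI}.

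Without unimodularity the answer can be negative. Every symmetric space of noncompact type is isometric to a nondegenerate group, and most of its is"-ometries do not preserve height. The quasi-isometries of higher-rank symmetric spaces were determined by Kleiner--Leeb and Eskin--Farb \cite{KleinerLeeb,EskinFarb}. For some other non-unimodular groups of higher rank, Bourdon--R\'emy and Grayevsky--Pallier have found quasi-isometry invariants \cite{BourdonRemy,GP}, but these do not describe the quasi-isometries themselves.

Levitin proposed a description for \textit{Sol-type groups} \cite[Conjecture 8.2]{Levitin}. These are the groups with $N=\prod N_i$ in which $a\in A$ acts on $N_i$ by $e^{\alpha_i(a)D_i}$, for a derivation $D_i$ whose eigenvalues have positive real part. We merge factors whose $\alpha_i$ are positively proportional, and set
\[\chi_i=(\tr D_i)\,\alpha_i,\qquad \rho_i(x,y)=\inf\{e^{t\tr D_i}:\|e^{-tD_i}\log(x^{-1}y)\|\le1\}.\]

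\begin{thm}\label{SolType}
Let $G$ be a nondegenerate Sol-type group with no direct factor of rank one. Every quasi-isometry of $G$ is at bounded distance from a map
\[\Big(\prod_i x_i\Big)a\longmapsto\Big(\prod_i\varphi_i(x_i)\Big)La,\]
where $\sigma$ is a permutation, $\varphi_i:(N_i,\rho_i)\to(N_{\sigma i},\rho_{\sigma i})$ is a bi-Lipschitz bijection, and $L$ is linear with $\chi_{\sigma i}L=\chi_i$. In particular, $\prod_i BiLip(N_i,\rho_i)$ has finite index in $QI(G)$.
\end{thm}

This is Levitin's conjecture with two amendments. Some restriction on rank-one factors is needed, as $\mathbb H^2\times\mathbb H^2$ shows. Also, the permuted factors are bi-Lipschitz equivalent where the conjecture asks that they be isomorphic. Rotational parts of the $D_i$ are invisible to the geometry, so isomorphism can fail.

Theorem \ref{SolType} is a special case of a result for arbitrary $N$. The \textit{ray} of a root $\alpha$ is $[\alpha]=\R_{>0}\alpha$. The root spaces on this ray span the Lie algebra of a subgroup $N_{[\alpha]}$, and $\chi_{[\alpha]}(a)$ denotes the trace of $\ad a$ on that algebra. Two roots are \textit{transverse} if they are linearly independent. A root $\beta$ is \textit{free} if the root spaces off $[\beta]$ span an ideal.

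\begin{Def}
Let $\gamma$ be a root and let $\gamma(v)=2$. The reflection $\tau(a)=a-\gamma(a)v$ is a \textit{Weyl reflection} of $G$ if it permutes the rays transverse to $\gamma$, and $\beta(v)\le0$ for every free root $\beta$ transverse to $\gamma$.
\end{Def}

For a symmetric space, the free rays are those of the simple roots, and the simple reflections are Weyl reflections. A direct factor of rank one also gives a Weyl reflection. When the subgroups $N_{[\alpha]}$ commute with one another there are no others. In general, a Weyl reflection is an exact symmetry of a finite configuration of rays, and can be found or excluded by inspection.

\begin{thm}[Main Theorem]\label{Main}
Let $G=N\rtimes A$ and $G'=N'\rtimes A'$ be nondegenerate, and suppose that one of them has no Weyl reflection. For every quasi-isometry $f:G\to G'$ there are a bijection $\varphi:N\to N'$, a linear isomorphism $L:A\to A'$ and $b\in A'$ such that
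\[d\big(f(na),\ \varphi(n)(La+b)\big)\le C\qquad(n\in N,\ a\in A).\]
The constant $C$ depends only on the groups, their metrics and the constants of $f$. There is a bijection $\sigma$ from the rays of $G$ to those of $G'$ such that $\chi_{\sigma[\alpha]}L=\chi_{[\alpha]}$, and $\varphi$ maps left cosets of $N_{[\alpha]}$ onto left cosets of $N'_{\sigma[\alpha]}$.
\end{thm}

Since $\sigma$ determines $L$, only finitely many $L$ occur. Taking $N$ abelian removes unimodularity from Peng's theorem for groups without rank-one factors. The Main Theorem does not contain the height theorem of \cite{OpenAI}, which allows zero roots and rank one. We also make no claim about groups that have a Weyl reflection. In particular, we do not treat Sol-type groups with a rank-one factor.

We give two applications. The first extends a theorem of \cite{EFW1} on non-unimodular Sol groups.

\begin{thm}\label{NoGroups}
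A nondegenerate, non-unimodular group without Weyl reflections is not quasi-isometric to any finitely generated group.
\end{thm}

The second concerns \textit{rough isometries}, the quasi-isometries that change distances by a bounded additive amount. As in \cite{Levitin}, a left-invariant Riemannian metric is \textit{perpendicularly split} if some subgroup complementary to $N$ is orthogonal to $N$. Levitin obtained the first assertion below conditionally on his conjecture, following the rank-one work of Le Donne--Pallier--Xie \cite{LDPX}.

\begin{thm}\label{Rough}
Let $G$ be as in Theorem \ref{SolType}. A finite-index subgroup of $QI(G)$ consists of rough isometries of every perpendicularly split metric. If such a metric induces the quadratic form $\sum\chi_i^2$ on $G/N$, then all quasi-isometries are rough isometries.
\end{thm}

\subsection*{Outline of the paper}

Section \ref{sec:Prelim} fixes notation. In Section \ref{sec:Bounded} we reduce the Main Theorem to the statement that height is affine on asymptotic cones. The device used there, of reading heights from Haar volumes of boundary images and then averaging, comes from \cite{OpenAI}. Lemma \ref{Holonomy} is modeled on the product structure of conditional measures in \cite{EinsiedlerKatok}.

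In Section \ref{sec:Branching} we show that if two flats separate along a hyperplane while their images keep equal heights, then the derivative of the height is strongly constrained. As in coarse differentiation \cite{EFW1,Peng}, the difficulty is that the height might still fold. In \cite{OpenAI}, folding is excluded by a volume count that relies on unimodularity. In Section \ref{sec:Euclid} we exclude it by a regularity argument with a null Lagrangian, in the spirit of the theory of incompatible wells \cite{ChaudhuriMuller}. In Section \ref{sec:Random} we apply this to random flats, and then remove the randomness one coordinate at a time. Section \ref{sec:Applications} contains the applications.

\section{Preliminaries}\label{sec:Prelim}

Throughout, $G$ and $G'$ are nondegenerate and carry left-invariant Riemannian metrics. All quasi-isometries and their coarse inverses have constants bounded by a fixed $K$. The letters $C$ and $c$ denote positive constants depending on these data, and $\asymp$ means equality up to such factors.

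\subsection*{Roots and rays}

We have $[\n_\alpha,\n_\beta]\subset\n_{\alpha+\beta}$ and
\begin{equation}\label{eq:Ad}
\|\Ad(a)|_{\n_\alpha}\|\le C(1+|a|)^Ce^{\alpha(a)}.
\end{equation}
Refining the lower central series gives a basis $Y_1,\dots,Y_\ell$ of root vectors such that the spans $\mathfrak i_m$ of $Y_m,\dots,Y_\ell$ satisfy $[\n,\mathfrak i_m]\subset\mathfrak i_{m+1}$. Every $n\in N$ is a product $\exp(t_1Y_1)\cdots\exp(t_\ell Y_\ell)$, with $t_m$ polynomial in $\log n$. Because no root vanishes, $N$ is exponentially distorted \cite{Osin}:
\begin{equation}\label{eq:Distortion}
1+d(1,n)\asymp1+\log(1+\|\log n\|).
\end{equation}

Let $\cL$ be the set of linear isomorphisms $A\to A'$ that induce a bijection between the rays of $G$ and those of $G'$. For a root $\gamma$, let $W_\gamma$ be the group of linear automorphisms that fix $\ker\gamma$ pointwise and permute the rays transverse to $\gamma$.

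\begin{lemma}\label{Rays}
Suppose that $\cL\neq\emptyset$ and that one of the two groups has no Weyl reflection.
\begin{enumerate}
\item In both groups, the roots transverse to any root $\gamma$ span, and $W_\gamma$ is trivial or generated by a reflection.
\item For suitable inner products, $A$ and $A'$ are orthogonal sums of \emph{components} of dimension at least $2$. Each root vanishes on all components but one. Each $L\in\cL$ maps components to components by similarities, and $\cL$ is finite up to positive rescaling of the components.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements concern only the configuration of rays, which is the same in both groups. If the roots transverse to $\gamma$ all vanish on some $v\ne0$, we can arrange $\gamma(v)=2$, and this gives a Weyl reflection. So they span. An element of $W_\gamma$ that fixes the transverse rays fixes the transverse roots, since these are nonzero on $\ker\gamma$. It is therefore trivial. Thus $W_\gamma$ is a finite group fixing a hyperplane pointwise, which proves (1).

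Take the finest decomposition in which each root vanishes on all summands but one. By (1), no summand is a line. A linear map fixing every ray has all roots as eigenvectors of its transpose, so it is a positive scalar on each summand. This gives finiteness. The symmetries of one summand, normalized to have determinant $\pm1$, form a finite group. Choose an invariant inner product on one summand in each orbit of the symmetry group, and transport it to the other summands and to the other group.
\end{proof}

\subsection*{Asymptotic cones}

We use coordinates on the cone similar to those in \cite{Cornulier}. Fix a nonprincipal ultrafilter $\omega$ and scales $R_i\to\infty$. For a sequence $Y=(Y_i)$ of vectors or numbers, put $\ord Y=\lim_\omega R_i^{-1}\log\|Y_i\|$. Then $\ord(Y+Z)\le\max(\ord Y,\ord Z)$. Let $\bN$ be the nilpotent group of sequences $n$ in $N$ with $\ord\log n<\infty$. Let $\bI_m$ be the normal subgroup of sequences in $\exp\mathfrak i_m$, so that $\bI_1=\bN$ and $\bI_{\ell+1}=\{1\}$. For $a\in A$ define
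\[|n|_a=\max_\alpha\big(\ord(\log n)_\alpha-\alpha(a)\big)^+.\]
This is a $C$-Lipschitz function of $a$. If $\kappa$ bounds the nilpotency classes of $N$ and $N'$, the Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{eq:Product}
|n_1\cdots n_p|_a\le\kappa\max_j|n_j|_a\qquad\text{for every }p.
\end{equation}
It is essential that $\kappa$ does not depend on $p$.

The \textit{cone} is $X=\bN\times A$, where $(n,a)$ stands for the sequence of products $n_i\cdot(R_ia)$, with the pseudometric $\lim_\omega R_i^{-1}d$. We again write $q(n,a)=a$. By \eqref{eq:Ad} and \eqref{eq:Distortion},
\begin{equation}\label{eq:ConeMetric}
d\big((n,a),(m,b)\big)\asymp|a-b|+|n^{-1}m|_a.
\end{equation}
If $Y$ is a sequence in $\n_\alpha$ with $\ord Y=r$, we call $z=\exp Y$ an \textit{$\alpha$-element of level $r$}. Then $|z|_a=(r-\alpha(a))^+$, so the flats $\{n\}\times A$ and $\{nz\}\times A$ coincide exactly over $\{\alpha\ge r\}$. Such elements, with $r=-\infty$ allowed, generate $\bN$.

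A sequence of quasi-isometries $f_i:G\to G'$ with $f_i(1)=1$ induces a $K$-bi-Lipschitz \textit{cone map} $F:X\to X'$. Coarse inverses induce its inverse.

\section{From asymptotic cones to bounded error}\label{sec:Bounded}

\begin{thm}\label{Cone}
If $G$ or $G'$ has no Weyl reflection, then every cone map satisfies $qF=Lq$ for some $L\in\cL$.
\end{thm}

The proof occupies Sections \ref{sec:Branching}--\ref{sec:Random}. Here we deduce the Main Theorem from it. Let $f$ be as in that theorem, let $\bar f$ be a coarse inverse, and put $\psi_n(a)=qf(na)$.

\begin{lemma}\label{Descent}
There is a bijection $\sigma$ of rays, induced by an element of $\cL$, with the following property. If $\beta\in\sigma[\alpha]$ is a root and $\alpha(v)<0$, then
\[\beta\psi_n(a+tv)\le\beta\psi_n(a)-ct+C\qquad(n\in N,\ a\in A,\ t\ge0),\]
with constants that may depend on $v$. The same holds for $\bar f$ and $\sigma^{-1}$.
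\end{lemma}

\begin{proof}
The maps $L$ in Theorem \ref{Cone} lie in the compact set $\cL_0=\{L\in\cL:\|L^{\pm1}\|\le C\}$. For each $\epsilon>0$ there is an $R_0$, independent of $f$, such that every ball $B(x,R)$ with $R\ge R_0$ has an $L\in\cL_0$ with
\[|qf(y)-qf(x)-L(qy-qx)|\le\epsilon R\qquad(y\in B(x,R)).\]
Otherwise we translate a sequence of counterexamples to the identity and contradict Theorem \ref{Cone}.

Nested balls of comparable radii have maps $L$ that differ by $O(\epsilon)$, and the induced bijection of rays is locally constant on $\cL_0$. For small $\epsilon$ it is therefore one bijection $\sigma$ for all these balls. Now $\beta L(v)\le-c$ for every $L\in\cL_0$ inducing $\sigma$. Taking $\epsilon$ small in terms of $v$ gives the inequality. Finally, $L^{-1}$ approximates $\bar f$ on corresponding balls.
\end{proof}

\begin{lemma}\label{Flats}
There is a bijection $\varphi:N\to N'$ with $d(f(na),\varphi(n)\psi_n(a))\le C$ for all $n$ and $a$. It maps $nN_{[\alpha]}$ onto $\varphi(n)N'_{\sigma[\alpha]}$.
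\end{lemma}

\begin{proof}
Choose an $A'$-invariant central series $N'=M_1\supset M_2\supset\cdots$ in which each quotient is a vector group with a single root. Fix $n$ and write $f(na)=p(a)\psi_n(a)$. We show inductively that, after a left translation by an element of $N'$ and a bounded perturbation that keeps heights, $p$ takes values in $M_m$.

Suppose this holds for $m$. Let $t(a)$ be the image of $p(a)$ in $M_m/M_{m+1}$, and let $\beta$ be the root of this quotient. Write $\|w\|_a=\|\Ad(-\psi_n(a))w\|$. Then $\|t(a)-t(a')\|_a$ is bounded when $|a-a'|$ is. Choose $v$ as in Lemma \ref{Descent} for $\beta$. By \eqref{eq:Ad},
\[\|w\|_a\le C(1+j)^Ce^{-cj}\|w\|_{a+jv}\qquad(j\ge0).\]
Hence $t(a+jv)$ converges to a limit $t_\infty$ that does not depend on $a$, and $\|t(a)-t_\infty\|_a\le C$. Multiply $p(a)\psi_n(a)$ on the left by a lift of $-t_\infty$, and on the right by a bounded lift of $\Ad(-\psi_n(a))(t_\infty-t(a))$. This moves $p$ into $M_{m+1}$. The product of the translations defines $\varphi(n)$.

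No flat lies in a bounded neighborhood of another, so the map obtained in the same way from $\bar f$ is inverse to $\varphi$.

Let $u\in N_{[\alpha]}$ and $z=\varphi(n)^{-1}\varphi(nu)$. Given a root $\beta\in\sigma[\alpha_1]$ with $[\alpha_1]\ne[\alpha]$, choose $v$ with $\alpha_1(v)<0<\alpha(v)$. The points $n\cdot tv$ and $nu\cdot tv$ stay a bounded distance apart as $t\to\infty$. Thus $\Ad(-\psi_n(tv))\log z$ stays bounded, while $\beta\psi_n(tv)\to-\infty$ linearly. It follows that $(\log z)_\beta=0$. So $z\in N'_{\sigma[\alpha]}$, and $\bar f$ gives the reverse inclusion.
\end{proof}

Fix a ray $[\alpha]$, and define bijections $\varphi_n:N_{[\alpha]}\to N'_{\sigma[\alpha]}$ by $\varphi_n(x)=\varphi(n)^{-1}\varphi(nx)$.

\begin{lemma}\label{Holonomy}
If $\alpha_1$ is transverse to $\alpha$ and $u\in N_{[\alpha_1]}$, then $\varphi_{nu}=\varphi_n$.
\end{lemma}

\begin{proof}
Consider the roots that lie in the closed sector spanned by $\alpha$ and $\alpha_1$, but not on $[\alpha]$. They define a subgroup $M$ that contains $u$, is normalized by $N_{[\alpha]}$, and meets $N_{[\alpha]}$ trivially. Since $\sigma$ is induced by a linear map, the image rays define a subgroup $M'$ with the corresponding properties. As $M$ is generated by its ray subgroups, $\varphi(yM)\subset\varphi(y)M'$ for all $y$. For $x\in N_{[\alpha]}$ we get $\varphi(nu)\in\varphi(n)M'$ and $\varphi(nux)\in\varphi(nx)M'$. So $\varphi_{nu}(x)$ and $\varphi_n(x)$ agree modulo $M'$, and are equal.
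\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Put $\chi=\chi_{[\alpha]}$, $\chi'=\chi_{\sigma[\alpha]}$ and $B_r(a)=\{x\in N_{[\alpha]}:d(a,xa)\le r\}$. This set is symmetric, and its Haar volume is $e^{\chi(a)}\vol B_r(0)$. Define $B'_r$ likewise in $N'_{\sigma[\alpha]}$. Lemma \ref{Flats}, applied to $f$ and $\bar f$, gives constants $r$ and $r'$ with
\[B'_1(\psi_n(a))\subset\varphi_n(B_r(a))\subset B'_{r'}(\psi_n(a)).\]
With Lemma \ref{Descent}, this shows that $\varphi_n$ is a homeomorphism. It also shows that
\begin{equation}\label{eq:Volume}
\vol\varphi_n(B_r(a))\asymp e^{\chi'\psi_n(a)}.
\end{equation}

Let $u\in N_{[\alpha_1]}$. By Lemma \ref{Holonomy} and \eqref{eq:Volume}, $\chi_{\sigma[\alpha]}(\psi_{nu}-\psi_n)$ is uniformly bounded for every $\alpha$ transverse to $\alpha_1$. These functionals span, by Lemma \ref{Rays}, so $|\psi_{nu}-\psi_n|\le C$. Every element of $N$ is a product of $\ell$ such elements $u$. Therefore $|\psi_n-\psi_1|\le C$ for all $n$.

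Return to the fixed ray. Let $\nu(S)=\vol\varphi_1(S)$ and $e(a)=\exp(\chi'\psi_1(a)-\chi(a))$. Then $\nu(xB_r(a))\asymp e(a)\vol B_r(a)$ for all $x\in N_{[\alpha]}$. Integrating over $x\in S$, and over $x\in SB_r(a)$, Fubini's theorem gives
\[e(a)\vol S\le C\nu(SB_r(a)),\qquad \nu(S)\le Ce(a)\vol(SB_r(a))\]
for every compact $S$. Hence $e(a')\vol S\le Ce(a)\vol(SB_r(a')B_r(a))$. Choose $S=B_r(a'')$ containing both $B_r(a)$ and $B_r(a')$. Then $\vol S^3\le C\vol S$, so $e(a')\le Ce(a)$ for all $a$ and $a'$.

Put $b=\psi_1(0)$. We have shown that $\chi_{\sigma[\alpha]}(\psi_1-b)-\chi_{[\alpha]}$ is bounded by $C$ for every ray. Since these functionals span, there is a linear isomorphism $L$ with $\chi_{\sigma[\alpha]}L=\chi_{[\alpha]}$ for all rays and $|\psi_1(a)-La-b|\le C$. Lemma \ref{Flats} completes the proof.
\end{proof}

\section{Branching of flats}\label{sec:Branching}

\begin{Def}
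A \textit{sheet} is a $K_0$-bi-Lipschitz map $P:A\to X'$, for any choice of scales. A \textit{profile} is a locally uniform limit of heights $qP$ of sheets. A profile $\psi$ \textit{branches along} a root $\alpha$ of $G$, on an open convex set $\Omega$, if the following holds. For every $r\in\alpha(\Omega)$, every compact $B\subset\Omega$ and every $\delta>0$, there are sheets $P$ and $\tilde P$ in one cone whose heights are within $\delta$ of $\psi$ on $B$, and
\begin{equation}\label{eq:Twins}
K_0^{-1}(r-\alpha(a))^+\le d(P(a),\tilde P(a))\le K_0(r-\alpha(a))^+\qquad(a\in A).
\end{equation}
\end{Def}

We fix $K_0$ so large that, for any cone map $F$ and any $\alpha$-element $z$ of level $r$, the maps $F(n,\cdot)$ and $F(nz,\cdot)$ are sheets satisfying \eqref{eq:Twins}. Being a profile, and branching, are preserved by locally uniform limits. They are also preserved by the \textit{rescalings} $\psi\mapsto t^{-1}(\psi(a_0+t\,\cdot)-\psi(a_0))$, as one sees by translating the target and replacing $R_i$ by $tR_i$.

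Write a sheet as $P=(p,qP)$. If $qP(a)$ is within $\delta$ of a point $y$, then \eqref{eq:ConeMetric} gives
\begin{equation}\label{eq:Step}
|p(a)^{-1}p(a')|_y\le C\delta\qquad\text{whenever }|a-a'|\le\delta.
\end{equation}
Subdividing a segment and using \eqref{eq:Product}, we get $\operatorname{diam}qP([a,a'])\ge c|a-a'|$. This passes to profiles, so the derivative $\nabla\psi$ of a profile is injective wherever it exists. Applying this to a cone map and its inverse shows that quasi-isometric groups have the same rank. From now on we assume $\dim A=\dim A'$, so these derivatives are invertible.

\begin{lemma}\label{NearFlat}
Let $V\subset A$ be a subspace and let $\psi:V\to A'$ be $C$-Lipschitz. Suppose that, for every root $\beta$ of $G'$, either $\beta\psi$ is constant or there is $e\in V$ with $\beta\psi(a+te)=\beta\psi(a)-t$ for all $a$ and $t$. Then every ball $B\subset V$ lies in a ball $B^+$ with the following property. If $\delta>0$ and a sheet satisfies $|qP-\psi|\le\delta$ on $B^+$, then some $n\in\bN'$ has $d(P(a),(n,\psi(a)))\le C\delta$ for all $a\in B$.
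\end{lemma}

\begin{proof}
For each ball $B$ and root $\beta$ there are a larger ball and a point $a_0$ such that every $a\in B$ is joined to $a_0$, inside the larger ball, by a path on which $\beta\psi\le\beta\psi(a)$. In the nonconstant case, go from $a$ to $a+Te$ and then straight to $a_0=Te$, for large $T$. Choose $B^+$ by enlarging in this way once for each vector of the basis $(Y_m)$ of $\n'$.

We move $p$ successively into the subgroups $\bI'_m$, on these decreasing balls. We allow left multiplication by a constant, and right multiplication of $p(a)$ by an element with $|\cdot|_{\psi(a)}\le C\delta$. Both preserve \eqref{eq:Step} with $y=\psi(a)$, after enlarging $C$.

Suppose $p$ takes values in $\bI'_m$. Let $t(a)$ be the $Y_m$-coordinate of $\log p(a)$, and let $\beta$ be the root of $Y_m$. This coordinate is additive on $\bI'_m$. Applying \eqref{eq:Step} along the path from $a$ to $a_0$ gives $\ord(t(a)-t(a_0))\le\beta\psi(a)+C\delta$. We may therefore replace $p(a)$ by
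\[\exp(-t(a_0)Y_m)\,p(a)\exp\big((t(a_0)-t(a))Y_m\big)\in\bI'_{m+1}.\]
After the last step $p$ is trivial.
\end{proof}

\begin{lemma}\label{Derivative}
Let $\psi$ branch along $\alpha$ on $\Omega$, and let $T=\nabla\psi(a)$ exist at some $a\in\Omega$. Then $\alpha T^{-1}$ is a positive multiple of a root $\beta$ of $G'$. If $\beta$ is free, then every path in $\Omega$ that starts at $a$ and on which $\beta\psi\le\beta\psi(a)$ stays in $\{\alpha\le\alpha(a)\}$.
\end{lemma}

\begin{proof}
Take $a=0$ and $\psi(0)=0$. For every root $\beta$ that is not a positive multiple of $\alpha T^{-1}$, choose $x_\beta$ with $\alpha(x_\beta)\ge1$ and $\beta(Tx_\beta)\le0$. Let $B$ contain $0$ and these points, and let $B^+$ be given by Lemma \ref{NearFlat} for the map $T$. Given a small $\delta$, rescale so that $|\psi-T|\le\delta$ on $B^+$, and choose $P$ and $\tilde P$ with $r=1$.

On $B$ the two sheets are within $C\delta$ of $(n,T\cdot)$ and $(\tilde n,T\cdot)$. Put $z=n^{-1}\tilde n$. The sheets agree at $x_\beta$, so $\ord(\log z)_\beta\le C\delta$ for each of the roots above. They are $K_0^{-1}$ apart at $0$, so $|z|_0\ge c$. Hence $\ord(\log z)_\beta\ge c$ for some root $\beta$ that is a positive multiple of $\alpha T^{-1}$.

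If $\beta$ is free, deleting the other rays is a homomorphism $w\mapsto\bar w$, and $|\bar z|_0\ge c$. Also $|\bar w|_0\le|w|_y$ whenever $\beta(y)\le0$. Suppose that a path as in the statement reaches $\{\alpha>0\}$. By rescaling further we may assume that it ends in $\{\alpha\ge1\}$, where the sheets agree. We may also require their heights to be within $\delta$ of $\psi$ along it. Follow the path out on $P$ and back on $\tilde P$. By \eqref{eq:Step}, this writes $\bar z$ as a finite product of elements with $|\cdot|_0\le C\delta$. For small $\delta$ this contradicts \eqref{eq:Product}.
\end{proof}

The next lemma is the source of the sign condition in the definition of a Weyl reflection.

\begin{lemma}\label{Fold}
Suppose that $G'$ has no Weyl reflection. Let $L\in\cL$, let $\gamma$ be a root of $G$, and let $\tau(a)=a-\gamma(a)v$ be a reflection in $W_\gamma$. Let $\psi$ be a profile that, near each point of a convex open set $\Omega$, branches along all roots transverse to $\gamma$. Let $h$ be a Lipschitz function with $h'\in\{0,1\}$ almost everywhere, and suppose that
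\[\beta\psi(a)=\beta L\big(a-h(\gamma(a))v\big)+\mathrm{const}\qquad(a\in\Omega)\]
for every root $\beta$ of $G'$ with $\beta(Lv)\ne0$. Then $h$ is concave on $\gamma(\Omega)$.
\end{lemma}

\begin{proof}
Since $L\tau L^{-1}$ is not a Weyl reflection, some free root $\beta$ transverse to $\gamma L^{-1}$ has $\beta(Lv)>0$. Put $w=\beta\psi$. At almost every $a$, the derivative $\nabla w(a)$ is $\beta L$ or $\beta L\tau$. Both are positive multiples of roots transverse to $\gamma$.

The level sets of $w$ are Lipschitz graphs, since $\beta L$ is nonzero on $\ker\gamma$. So paths in the level set of $a$ reach every value $s$ of $\gamma$ near $s_0=\gamma(a)$, locally uniformly in $a$. By Lemma \ref{Derivative}, the endpoint $x$ of such a path satisfies
\[0\ge\nabla w(a)(x-a)=\beta(Lv)\big(h(s)-h(s_0)-h'(s_0)(s-s_0)\big).\]
Thus $h$ lies locally below almost all of its tangent lines, and is concave.
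\end{proof}

\section{Rigidity in Euclidean space}\label{sec:Euclid}

In this section $G'$ has no Weyl reflection, and $G$ and $G'$ have the same number of rays. The second assumption will be verified in Lemma \ref{Recurrence}.

\begin{prop}\label{Affine}
A profile $\psi$ that branches along every root on a convex open set $\Omega$ is affine on $\Omega$, with linear part in $\cL$.
\end{prop}

By Lemma \ref{Derivative} and the count of rays, $\nabla\psi\in\cL$ almost everywhere. Use the inner products of Lemma \ref{Rays}. Fix a component $V'$ of $A'$, with projection $\pi$. It suffices to show that $\pi\psi$ is affine. Let $\lambda_0$ be the Lipschitz constant of $\pi\psi$ on $\Omega$, and put $u=\pi\psi/\lambda_0$. Then
\[\nabla u(x)=\lambda(x)Q(x),\qquad 0<\lambda(x)\le1,\quad Q(x)\in\cQ.\]
Here $\cQ$ is a finite set of maps, each an isometry from one component of $A$ onto $V'$ and zero on the other components. Choose $Q_0\in\cQ$ so that derivatives $\lambda Q_0$ occur with $\lambda$ arbitrarily close to $1$. Use $Q_0$ to identify $V'$ with a component $V$ of $A$. Then $Q_0$ is the orthogonal projection onto $V$.

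A \textit{blow-up} is a limit $\hat u:A\to V$ of rescalings of $u$ whose rescaled domains exhaust $A$. The blow-ups form a compact set. Each equals $\pi\hat\psi/\lambda_0$ for a profile $\hat\psi$ that branches along every root on $A$, so its derivative has the same form as that of $u$. We will also use the following observation.
\begin{quote}
$(*)$ If rescalings of $u$ converge uniformly on a ball to some $Q\in\cQ$, then their derivatives converge to $Q$ in $L^2$.
\end{quote}
Indeed, the derivatives converge weakly, and their Hilbert--Schmidt norms are at most that of $Q$.

For a linear map $M:A\to V$, let $J(M)$ be the sum of the principal $2\times2$ minors of $M|_V$. This is a null Lagrangian. For a Lipschitz map $g$ and a cutoff function $\zeta$, integration by parts gives
\begin{equation}\label{eq:Null}
\Big|\int\zeta J(\nabla g)\Big|\le C\int|\nabla\zeta|\,|g|\,|\nabla g|.
\end{equation}
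The same integration by parts shows that $J(\nabla g)$ is weakly continuous under uniform convergence with bounded Lipschitz constants.

If $S$ is the symmetric part of $M|_V$, then $J(M)\ge J(S)$. For $M=Q_0-\lambda Q$, the matrix $S$ is positive semidefinite. It is definite unless $\lambda=1$ and $Q|_V$ is orthogonal, in which case its rank is that of $I-Q|_V$. As $\dim V\ge2$, we conclude that
\begin{equation}\label{eq:Positive}
J(Q_0-\lambda Q)\ge0,\ \text{ with equality only if $\lambda=1$ and $Q|_V$ is the identity or a reflection.}
\end{equation}

\begin{lemma}\label{ZeroJ}
If a blow-up satisfies $J(Q_0-\nabla\hat u)=0$ almost everywhere, then $\hat u\in\cQ$.
\end{lemma}

\begin{proof}
By \eqref{eq:Positive}, $\hat u$ factors through $V$. On $V$, the map $x-\hat u(x)$ is the gradient of a $C^{1,1}$ convex function $\Theta$ whose Hessian has rank at most one.

We claim that at most one reflection occurs on a set of positive measure. Suppose that two do, with independent normals $\nu_1$ and $\nu_2$. Choose points $x_1$ and $x_2$ of the two sets and a third point, all generic, and let $\Pi\subset V$ be the plane through them. By Fubini's theorem, the Hessian of $\Theta|_\Pi$ is singular almost everywhere. So the gradient of $\Theta|_\Pi$ has an image of zero area. The gradient image of a convex function on a plane contains the interior of its own convex hull \cite[\S23]{Rockafellar}. It therefore lies in a line. But the Hessians at $x_1$ and $x_2$ have ranges spanned by the projections of $\nu_1$ and $\nu_2$ to $\Pi$, which are independent. This proves the claim.

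If no reflection occurs we are done. Otherwise
\[\hat u(a)=Q_0\big(a-h(\nu(a))v\big),\qquad h'\in\{0,1\},\]
where $v\in V$ and the reflection $\tau(a)=a-\nu(a)v$ permutes all rays of $G$. We must show that $h'$ is constant.

Suppose that $\ker\nu$ is the kernel of a root. Since $\tau$ permutes the rays, there are roots on both $[\nu]$ and $[-\nu]$. Apply Lemma \ref{Fold} to each, using an $L\in\cL$ with $\pi L=\lambda_0Q_0$. We find that $h'$ is both nonincreasing and nondecreasing.

Suppose that $\ker\nu$ is not the kernel of a root. Almost everywhere $\nabla\hat\psi$ maps $V$ onto $V'$, so the other components of $\hat\psi$ are constant on $V$. For a root $\beta$ of the component $V'$, the function $\beta\hat\psi$ has a constant nonzero derivative along some direction of $V\cap\ker\nu$. Thus Lemma \ref{NearFlat} applies to $\hat\psi|_V$. Since sheets are $K_0$-bi-Lipschitz, it shows that $\hat\psi|_V$ is injective. So $s-2h(s)$ is monotone, and again $h'$ is constant.
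\end{proof}

Put $g=Q_0-u$ and $E=\{x\in\Omega:Q(x)\neq Q_0\}$. In the rest of this section, constants may depend on $u$.

\begin{lemma}\label{Energy}
There are $\Lambda\ge1$ and $c>0$ such that, if $B(x,\Lambda t)\subset\Omega$ and $E$ fills exactly half of $B(x,t)$, then $\int_{B(x,\Lambda t)}J(\nabla g)\ge ct^k$.
\end{lemma}

\begin{proof}
Otherwise, weak continuity and \eqref{eq:Positive} give a blow-up to which Lemma \ref{ZeroJ} applies. By $(*)$, the density of $E$ in the rescaled unit balls then tends to $0$ or $1$.
\end{proof}

\begin{lemma}\label{Regularity}
There is $\delta>0$ such that, if $g$ oscillates by at most $\delta t$ on a ball $B\subset\Omega$ of radius $t$, then $u$ is affine on $\frac12B$.
\end{lemma}

\begin{proof}
Put $\vartheta=1-\lambda$. Then $\nabla g=\vartheta Q_0+Z$, where $Z$ is bounded and vanishes off $E$. For a ball $B\subset\Omega$, let $\eta=\eta(B)$ be the density of $E$ and let $\theta=\theta(B)$ be the mean of $\vartheta$. We first show that, when both are small enough,
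\begin{equation}\label{eq:Decay}
\eta(\tfrac12B)\le\tfrac14\eta(B),\qquad\theta(\tfrac12B)\le\theta(B)+C\eta(B)^{1/2}.
\end{equation}

Rescale so that $B=B(0,2)$. Use orthonormal coordinates that begin with a basis of $V$. For each $j$ choose $i\in\{1,2\}$ different from $j$. Equality of the mixed partial derivatives of $g_i$ gives
\begin{equation}\label{eq:Curl}
\partial_j\vartheta=\partial_iZ_{ij}-\partial_jZ_{ii}
\end{equation}
as distributions. For $1<p<\infty$, Ne\v cas's inequality $\|\vartheta-\theta\|_{L^p(B)}\le C\|\nabla\vartheta\|_{W^{-1,p}(B)}$ \cite{Necas} yields $\|\vartheta-\theta\|_p\le C\eta^{1/p}$. The case $p=2$ gives the second part of \eqref{eq:Decay}.

Let $\tilde g$ be $g-\theta Q_0$ minus its mean. Then $\|\nabla\tilde g\|_p\le C\eta^{1/p}$. Fix $p<2$ so close to $2$ that the Sobolev--Poincar\'e inequality gives $\|\tilde g\|_2\le C\eta^{1/p}$. Take a cutoff $0\le\zeta\le1$ supported in $B$ and equal to $1$ on $B(0,3/2)$. By \eqref{eq:Null},
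\[\int\zeta J(\nabla\tilde g)\le C\eta^{1/p+1/2}.\]

We now bound the same integral from below. If $\eta$ is small, almost every point of $E\cap\frac12B$ is the center of a ball of radius at most $1/(2\Lambda)$ that $E$ fills exactly half of. Vitali's lemma selects such balls $B_i$ with the $\Lambda B_i$ disjoint and $\sum|B_i|\ge c|E\cap\frac12B|$. The set $U=(E\cap B)\cup\bigcup\Lambda B_i$ has measure at most $C\eta$. Off $U$ we have $\nabla\tilde g=(\vartheta-\theta)Q_0$, so $J(\nabla\tilde g)\ge0$. On $U$ we have $J(\nabla\tilde g)\ge J(\nabla g)-C\theta$. By \eqref{eq:Positive} and Lemma \ref{Energy},
\[\int\zeta J(\nabla\tilde g)\ge c\,\eta(\tfrac12B)-C\theta\eta.\]
Therefore $\eta(\frac12B)\le C(\theta+\eta^{1/p-1/2})\eta$, which proves \eqref{eq:Decay}.

Now let $B$ be as in the statement. By $(*)$, taking $\delta$ small makes $\eta(B)$ and $\theta(B)$ as small as we wish. The same is then true of the ball of radius $t/2$ about any $y\in\frac12B$. We can iterate \eqref{eq:Decay} at $y$, because the increments of $\theta$ form a geometric series. So $E$ has density zero at every such $y$, and $E\cap\frac12B$ is null. By \eqref{eq:Curl}, $\vartheta$ is constant on $\frac12B$.
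\end{proof}

\begin{proof}[Proof of Proposition \ref{Affine}]
Suppose a blow-up $\hat u$ equals $Q_0$ on a closed half-space bounded by a linear hyperplane $H$. For a unit vector $e\in V\cap H$, the $1$-Lipschitz function $\langle\hat u(x),e\rangle$ equals $\langle x,e\rangle$ on the line $\R e$, and hence everywhere. So $Q_0-\nabla\hat u$ has rank at most one, and Lemma \ref{ZeroJ} gives $\hat u=Q_0$.

By compactness there is $\lambda_1<1$ with the following property. If a blow-up equals $\lambda Q_0$ on such a half-space, with $\lambda_1<\lambda\le1$, then its difference from $Q_0$ oscillates by less than $\delta$ on the unit ball.

Choose a point where $\nabla u=\lambda Q_0$, with $\lambda>\lambda_1$ and $1-\lambda<\delta/4$. By Lemma \ref{Regularity}, $u$ agrees with an affine map near this point. Let $\Omega_0$ be the interior of the set where it agrees with that map. If $\Omega_0\ne\Omega$, some open ball in $\Omega_0$ has a boundary point $x\in\Omega\setminus\Omega_0$. A blow-up at $x$ equals $\lambda Q_0$ on a half-space. Lemma \ref{Regularity} therefore applies to a small ball about $x$, and $x\in\Omega_0$. This is a contradiction.
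\end{proof}

\section{Random flats}\label{sec:Random}

Fix a cone map $F$, and now write $\psi_n=qF(n,\cdot)$ for $n\in\bN$.

\begin{Def}
A \textit{random flat} is a finitely additive probability measure $\mu$, defined on all subsets of $\bN$ and concentrated on a set where $|n|_0$ is bounded. A \textit{profile of $\mu$} is a map $\psi$ such that $\mu\{n:\psi_n\in\mathcal U\}>0$ for every locally uniform neighborhood $\mathcal U$ of $\psi$. We say that $\mu$ is \textit{$m$-generic at $a$} if, for some $\epsilon>0$, it is invariant under right multiplication by every $w\in\bI_m$ with $|w|_a<\epsilon$.
\end{Def}

The maps $\psi_n$ concerned lie in a compact set, by the Arzel\`a--Ascoli theorem. Profiles of $\mu$ are the points in the support of the image of $\mu$ in that set. For finitely additive probability measures on compact spaces, supports are nonempty, and continuous maps take supports onto supports. Note also that being $m$-generic at $a$ is an open condition on $a$.

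\begin{lemma}\label{Recurrence}
If $\mu$ is $1$-generic at every point of a convex open set $\Omega$, then its profiles branch along every root on $\Omega$. Consequently, $G$ and $G'$ have the same number of rays.
\end{lemma}

\begin{proof}
Let $z$ be an $\alpha$-element of level $r=\alpha(a)$, with $a\in\Omega$. Then $|z|_a=0$, so $\mu$ is invariant under $z$. The set of $n$ for which $\psi_n$ is close to a given profile has positive measure. By Poincar\'e recurrence it contains a pair $n$, $nz^j$ with $j\ge1$. Since $z^j$ also has level $r$, this pair gives the required sheets.

By \eqref{eq:Product}, the elements with $|w|_0<1$ generate a subgroup on which $|\cdot|_0$ is bounded. It is nilpotent, so it has an invariant mean, which is $1$-generic near $0$. Lemma \ref{Derivative} then injects the rays of $G$ into those of $G'$. The inverse cone map gives the opposite inequality.
\end{proof}

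\begin{lemma}\label{Resample}
Let $\gamma$ be the root of $Y_m$, and let $\mu$ be $(m+1)$-generic at $a_0$. For every small ball $\Omega$ about $a_0$ and every $s\in\gamma(\Omega)$, there is a random flat $\mu_s$ that is $(m+1)$-generic on $\Omega$ and $m$-generic on $\Omega\cap\{\gamma<s\}$. Every profile of $\mu$ agrees on $\{\gamma\ge s\}$ with a profile of $\mu_s$.
\end{lemma}

\begin{proof}
Let $\theta$ be an invariant mean on the abelian group $U=\{\exp(tY_m):\ord t\le s\}$, and put
\[\mu_s(S)=\int_U\mu(Su^{-1})\,d\theta(u).\]
This measure is invariant under right multiplication by $U$. Let $\epsilon$ be as in the definition for $\mu$ at $a_0$. If $\Omega$ is small, then $|u|_{a_0}<\epsilon/\kappa$ on $U$. For $w\in\bI_{m+1}$ with $|w|_{a_0}<\epsilon/\kappa$, each $uwu^{-1}$ preserves $\mu$, by \eqref{eq:Product}. So $w$ preserves $\mu_s$, and $\mu_s$ is $(m+1)$-generic on $\Omega$ if $\Omega$ is small.

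Suppose that $a\in\Omega$ and $\gamma(a)<s$. Every $w\in\bI_m$ with $|w|_a$ small enough is a product $uw'$ with $u\in U$, $w'\in\bI_{m+1}$ and $|w'|_a\le\kappa|w|_a$. Hence $\mu_s$ is $m$-generic at $a$. The last assertion holds because $\psi_{nu}=\psi_n$ on $\{\gamma\ge s\}$ for all $u\in U$.
\end{proof}

\begin{prop}\label{Induction}
Suppose that $G'$ has no Weyl reflection, and let $1\le m\le\ell+1$. If $\mu$ is $m$-generic at $a_0$, then every profile of $\mu$ is affine near $a_0$, with linear part in $\cL$.
\end{prop}

\begin{proof}
The case $m=1$ is Lemma \ref{Recurrence} together with Proposition \ref{Affine}. Assume the statement for $m$, and let $\gamma$ be the root of $Y_m$. Let $\mu$ be any random flat that is $(m+1)$-generic on a convex open set $\Omega$, and let $\psi$ be a profile of $\mu$. We call the sets $\Omega\cap\{\gamma=s\}$ \textit{slices}.

\smallskip
\textit{Step 1: $\psi$ is affine on each slice, and its slope there is the restriction of some $L_s\in\cL$.} Apply Lemma \ref{Resample} at a point of the slice. By induction, the resulting profile of $\mu_s$ is affine on a half-ball below the slice. It agrees with $\psi$ on the slice. So the claim holds locally, and slices are connected.

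\smallskip
\textit{Step 2: near each $a_0\in\Omega$, $\psi$ branches along every root $\alpha$ transverse to $\gamma$.} Take a small ball $\Omega_1$ about $a_0$. For an $\alpha$-element $z$ of level $r\in\alpha(\Omega_1)$, the quantity $|z|_{a_0}$ is small. By \eqref{eq:Product} and the normality of $\bI_{m+1}$, the right translate $\mu z$ is $(m+1)$-generic on $\Omega_1$.

By transversality there is a smaller concentric ball $\Omega_0$ such that, for $r\in\alpha(\Omega_0)$, every slice of $\Omega_1$ that meets $\Omega_0$ also meets $\{\alpha>r\}$. For such an $r$, choose a point $(\psi,\tilde\psi)$ in the support of the joint distribution of $(\psi_n,\psi_{nz})$. The maps $\psi$ and $\tilde\psi$ agree on $\{\alpha\ge r\}$. By Step 1, applied to $\mu$ and to $\mu z$, both are affine on slices of $\Omega_1$. So they agree on $\Omega_0$. The sheets $F(n,\cdot)$ and $F(nz,\cdot)$, for suitable $n$, now show that $\psi$ branches.

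\smallskip
\textit{Step 3: $\nabla\psi\in LW_\gamma$ almost everywhere, for a single $L\in\cL$.} Let $\psi$ be differentiable at a point of the slice $\{\gamma=s\}$. By Step 1, $L_s^{-1}\nabla\psi$ fixes $\ker\gamma$ pointwise there. By Step 2 and Lemma \ref{Derivative}, it permutes the transverse rays. So it lies in $W_\gamma$, which has at most two elements.

Choose $e$ with $\gamma(e)=1$, and write $\psi(x+se)=T(s)x+b(s)$ for $x\in\ker\gamma$. The functions $T$ and $b$ are locally Lipschitz. For almost every $s$, the affine function $T'(s)x+b'(s)$ takes at most two values on the slice, so $T'(s)=0$. Thus all $L_s$ agree on $\ker\gamma$, and they lie in one coset of $W_\gamma$.

\smallskip
\textit{Step 4: conclusion.} Given $a_0$, shrink $\Omega$ as in Lemma \ref{Resample} and choose $s\in\gamma(\Omega)$ below $\gamma(a_0)$. Let $\psi^s$ be a profile of $\mu_s$ that agrees with $\psi$ on $\{\gamma\ge s\}$. By induction, $\psi^s$ is affine on $\Omega\cap\{\gamma<s\}$, with some linear part $L\in\cL$. Steps 1--3 apply to $\mu_s$, and give $\nabla\psi^s\in LW_\gamma$ on $\Omega$.

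If $W_\gamma$ is trivial, then $\psi^s$ is affine. Otherwise
\[\psi^s(a)=L\big(a-h(\gamma(a))v\big)+\mathrm{const},\]
where $h'\in\{0,1\}$ and $h'=0$ below $s$. By Lemma \ref{Fold}, $h'$ is nonincreasing, so it vanishes. In both cases $\psi$ is affine near $a_0$, with linear part $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cone}]
Passing to the inverse if necessary, assume that $G'$ has no Weyl reflection. A Dirac mass is $(\ell+1)$-generic everywhere. By Proposition \ref{Induction}, every $\psi_n$ is therefore affine, with linear part in $\cL$. If $z$ is an $\alpha$-element, then $\psi_n$ and $\psi_{nz}$ agree on a half-space, and hence everywhere. Such elements generate $\bN$, so $\psi_n=\psi_1$ for all $n$. Finally, $\psi_1(0)=0$.
\end{proof}

\section{Product maps, rough isometries and finitely generated groups}\label{sec:Applications}

Suppose that the ray subgroups commute with one another, so that every root is free. A Weyl reflection then has $\beta(v)\le0$ and $-\beta(v)=(\beta\tau)(v)\le0$ for all $\beta$ transverse to $\gamma$. So all transverse roots vanish on $v$, and $\R v$ together with the root spaces proportional to $\gamma$ spans a direct factor of rank one. The Main Theorem thus applies to every such group without rank-one factors.

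\begin{proof}[Proof of Theorem \ref{SolType}]
The ray subgroups are the $N_i$. The map $\varphi$ takes cosets of $N_i$ to cosets of $N_{\sigma i}$, so it is a product of bijections $\varphi_i$. Discarding $b$ changes the map by a bounded amount.

Two points $xa$ and $ya'$ are boundedly close exactly when $|a-a'|$ and all the ratios $\rho_i(x_i,y_i)/e^{\chi_i(a)}$ are bounded. Given distinct $x,y\in N_i$, choose $a$ with $e^{\chi_i(a)}=\rho_i(x,y)$. Since $\chi_{\sigma i}L=\chi_i$, we get $\rho_{\sigma i}(\varphi_ix,\varphi_iy)\le C\rho_i(x,y)$. The inverse map gives the opposite bound.

Conversely, the same criterion shows that any map of the stated form is coarsely Lipschitz, as is its inverse. Distinct maps of this form are not at bounded distance. Those with $\sigma$ trivial form the required subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Rough}]
Let $A$ be the complement orthogonal to $N$. The roots do not depend on the choice of complement, and the $N_i$ remain the ray subgroups. So the Main Theorem applies in these coordinates.

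By \cite[Proposition 7.4]{Levitin}, any two points $x$ and $y$ are joined by a path of length at most $d(x,y)+C$ that consists of boundedly many arcs in flats and boundedly many arcs of bounded length. Suppose $L$ is an isometry of $A$. Then $na\mapsto\varphi(n)La$ preserves the lengths of arcs of the first kind, and keeps the endpoints of arcs of the second kind boundedly close. As in \cite[Theorem 8.3]{Levitin}, it increases distances by at most a constant. So does its inverse.

The quasi-isometries with $L=I$ form a subgroup of finite index, and every $L$ preserves $\sum\chi_i^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NoGroups}]
Let $j:\Gamma\to G$ be a quasi-isometry from a finitely generated group, with $j(1)=1$. Left multiplication in $\Gamma$ induces quasi-isometries $f_g$ of $G$ with uniform constants. Their linear parts define a homomorphism to a finite group, and we replace $\Gamma$ by its kernel. The Main Theorem now gives $d(f_g(xa),f_g(x)a)\le C$ for all $g\in\Gamma$, $x\in G$ and $a\in A$.

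Let $B_r$ be the $r$-ball about $1$ in $G$, and put $S_r(a)=B_raB_r$. For each $r$ there is an $r'$ such that $x^{-1}y\in S_r(a)$ implies $f_g(x)^{-1}f_g(y)\in S_{r'}(a)$. Apply $f_{g^{-1}}$ to the points $1$ and $j(g)$. After enlarging $r'$, we see that $j(g)\in S_r(a)$ implies $j(g^{-1})\in S_{r'}(a)^{-1}$. For large fixed $r$, left Haar measure therefore satisfies
\[\vol S_1(a)\le C\,\#j^{-1}(S_r(a))\le C\,\#j^{-1}\big(S_{r'}(a)^{-1}\big)\le C\vol\big(S_{r'+1}(a)^{-1}\big).\]
The ball $B_{r'+1}$ is covered by finitely many left translates of $B_1$, and by finitely many right translates. So the last term is at most $C\Delta(a)^{-1}\vol S_1(a)$, where $\Delta$ is the modular function. Thus $\Delta$ is bounded above on $A$, and is trivial there. It is also trivial on $N$, so $G$ is unimodular.
\end{proof}

We end with a family in which the ray subgroups do not commute. Let $N$ be the product of the Heisenberg group and $\R$. Let $\R^2$ act diagonally, with roots $\alpha$, $\beta$, $\alpha+\beta$ on the first factor and $\delta$ on the second, and assume these four roots are pairwise transverse. A reflection in the kernel of one root that permutes the other three rays must fix one of them and exchange two. The four root lines then form a harmonic quadruple.

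So for all but finitely many directions of $\delta$, the group $G$ has no Weyl reflection, and all its quasi-isometries preserve height. If moreover $\delta\ne-2(\alpha+\beta)$, which transversality already ensures, then $G$ is non-unimodular and no finitely generated group is quasi-isometric to it. Deleting the factor $\R$ leaves the group underlying $SL_3(\R)/SO_3(\R)$, for which both conclusions are false.

\begin{thebibliography}{99}

\bibitem{BourdonRemy} M.~Bourdon and B.~R\'emy, \emph{De Rham $L^p$-cohomology for higher rank spaces and groups}, preprint, 2023.

\bibitem{ChaudhuriMuller} N.~Chaudhuri and S.~M\"uller, \emph{Rigidity estimate for two incompatible wells}, Calc. Var. Partial Differential Equations \textbf{19} (2004).

\bibitem{Cornulier} Y.~Cornulier, \emph{Dimension of asymptotic cones of Lie groups}, J. Topol. \textbf{1} (2008).

\bibitem{EinsiedlerKatok} M.~Einsiedler and A.~Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. \textbf{56} (2003).

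\bibitem{EskinFarb} A.~Eskin and B.~Farb, \emph{Quasi-flats and rigidity in higher rank symmetric spaces}, J. Amer. Math. Soc. \textbf{10} (1997).

\bibitem{EskinFisher} A.~Eskin and D.~Fisher, \emph{Quasi-isometric rigidity of solvable groups}, Proceedings of the ICM, Hyderabad, 2010.

\bibitem{EFW1} A.~Eskin, D.~Fisher and K.~Whyte, \emph{Coarse differentiation of quasi-isometries I}, Ann. of Math. \textbf{176} (2012).

\bibitem{EFW2} A.~Eskin, D.~Fisher and K.~Whyte, \emph{Coarse differentiation of quasi-isometries II}, Ann. of Math. \textbf{177} (2013).

\bibitem{Ferragut} T.~Ferragut, \emph{Geometric rigidity of quasi-isometries in horospherical products}, Algebr. Geom. Topol. \textbf{26} (2026), 863--954.

\bibitem{GP} I.~Grayevsky and G.~Pallier, \emph{Sublinear bilipschitz equivalence and the quasiisometric classification of solvable Lie groups}, J. Lond. Math. Soc. \textbf{113} (2026), e70537.

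\bibitem{KleinerLeeb} B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES \textbf{86} (1997).

\bibitem{LDPX} E.~Le Donne, G.~Pallier and X.~Xie, \emph{Rough similarity of left-invariant Riemannian metrics on some Lie groups}, Groups Geom. Dyn. \textbf{19} (2025), 227--263.

\bibitem{Levitin} D.~N.~Levitin, \emph{Left-invariant Riemannian distances on higher-rank Sol-type groups}, arXiv:2412.11290.

\bibitem{Necas} J.~Ne\v cas, \emph{Sur les normes \'equivalentes dans $W_p^{(k)}(\Omega)$ et sur la coercivit\'e des formes formellement positives}, Presses de l'Universit\'e de Montr\'eal, 1966.

\bibitem{OpenAI} OpenAI, \emph{Quasi-isometric recognition of virtually polycyclic groups}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Osin} D.~Osin, \emph{Exponential radicals of solvable Lie groups}, J. Algebra \textbf{248} (2002).

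\bibitem{Peng} I.~Peng, \emph{Coarse differentiation and quasi-isometries of a class of solvable Lie groups I, II}, Geom. Topol. \textbf{15} (2011).

\bibitem{Rockafellar} R.~T.~Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.

\end{thebibliography}

\end{document}
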